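\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title{On the cuspidal cohomology of $\SL_n$ over rings of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask for which number fields $K$ the groups $\SL_n(\cO_K)$ have cuspidal cohomology with trivial coefficients. We prove that, with finitely many exceptions, every totally real field and every CM field has such cohomology for all $n\geq 2$ at once. Neither $n$ nor the degree of the field is assumed to be bounded. More precisely, the minimum over $n$ of the dimension of the cuspidal cohomology has the Northcott property on the set of all abelian extensions of totally real fields. For totally real fields, we bound it from below by a power of the discriminant.
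\end{abstract}
\maketitle

\section{Introduction}

\subsection{The cuspidal cohomology problem}
Let $K$ be a number field, with ring of integers $\cO_K$ and discriminant $\Delta_K$. The cohomology of $\SL_n(\cO_K)$ contains a subspace spanned by the classes of cusp forms, whose dimension we denote by
\[
c_n(K):=\dim H^\ast_{\mathrm{cusp}}(\SL_n(\cO_K),\C).
\]
For $n=2$ and $K$ imaginary quadratic, deciding when this number vanishes is known as the \emph{cuspidal cohomology problem}. It does so for only finitely many fields, by work of Grunewald and Schwermer \cite{GS} and of Rohlfs \cite{Ro}, and Vogtmann \cite{Vog} completed the list of the fourteen exceptions.

The same question has been studied for $K=\Q$ and varying $n$. Fermigier \cite{Fe} and Miller \cite{Mi} showed that $c_n(\Q)=0$ for small $n$, and in fact for $2\leq n\leq 26$. The first non-zero classes were found by Boxer, Calegari and Gee \cite{BCG}, for $n\in\{79,105,106\}$.

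For general $n$ and large families of fields, cuspidal classes are known to exist on \emph{some} congruence subgroup (see \cite{LS} for $n\leq 3$, and \cite{BLS}). These results do not control the level, so they say nothing about $c_n(K)$. In this paper we solve the finiteness form of the cuspidal cohomology problem for all $n$, and for totally real and CM fields of all degrees. To our knowledge, this was open.

\subsection{Cusp forms of level one}
Following \cite{BCG}, we say that a cuspidal automorphic representation of $\GL_n(\A_K)$ has \emph{weight zero} if its archimedean component has the infinitesimal character of the trivial representation. It has \emph{level one} if it is unramified at every finite place.

Both properties are preserved by symmetric powers, and the symmetric powers of Hilbert modular forms are automorphic by a theorem of Newton and Thorne \cite{NT}. Over $\Q$ there is no cusp form of weight two and level one to start from, which is why \cite{BCG} combines symmetric powers with a change of weight. Over a totally real field $F$, the number of such forms is governed by the special value $\zeta_F(-1)$.

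Two obstacles remain. First, the symmetric powers of a form with complex multiplication are not cuspidal. When the degree of $F$ grows and its root discriminant stays bounded, the available bound for the number of these forms is exponential in the degree, as is the total number of forms, so the constants matter. Second, a CM field of large discriminant may have a small totally real subfield, over which there is no suitable form of level one.

\subsection{Main results}
Our first theorem concerns totally real fields and their solvable extensions.

\begin{theorem}[Totally real fields]\label{thm:real}
For all but finitely many totally real fields $F$, the following holds. Let $K/F$ be a finite solvable Galois extension, for instance $K=F$, and let $n\geq 2$. Then $\GL_n(\A_K)$ has at least $\Delta_F^{2/5}$ cuspidal representations of level one and weight zero, no two of which are twists of each other. Moreover,
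\[
c_n(K)\geq \Delta_F^{2/5}.
\]
\end{theorem}

The proof has three steps. Propositions \ref{prop:restriction} and \ref{prop:lifting} turn Hilbert modular forms without complex multiplication into independent cohomology classes. Proposition \ref{prop:count} bounds the number of these forms from below, in terms of $\zeta_F(-1)$ and of the class numbers of certain CM extensions of $F$. Finally, Proposition \ref{prop:values} shows that the special value dominates these class numbers, uniformly in the degree.

Our second theorem allows the totally real subfield to stay small. Let $\mathcal{A}$ be the set of isomorphism classes of number fields which are abelian over some totally real subfield. It contains all totally real fields and all their quadratic extensions, and hence all CM fields.

\begin{theorem}[Northcott property for cuspidal cohomology]\label{thm:main}
For every $B\in\R_{\geq 0}$, the set
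\[
\{K\in\mathcal{A}\colon c_n(K)\leq B\ \text{for some}\ n\geq 2\}
\]
is finite. Moreover, all but finitely many $K\in\mathcal{A}$ have the following two properties:
\begin{itemize}
\item $H^\ast_{\mathrm{cusp}}(\SL_n(\cO_K),\C)\neq 0$ for every $n\geq 2$;
\item $\GL_n(\A_K)$ has a cuspidal representation of level one and weight zero for every odd $n\geq 3$.
\end{itemize}
\end{theorem}

We prove this in Section \ref{sec:abelian}, using Hilbert modular forms whose ramification becomes scalar over $K$. For Bianchi groups, these give the twisted base changes studied by Finis, Grunewald and Tirao \cite{FGT}.

\subsection{Outlook}
Some exceptions are unavoidable, as $\Q$ and the fourteen fields of \cite{Vog} show. We do not determine the exceptional set, and we prove nothing about large $n$ for the fields which belong to it. Our method also relies on solvable base change, so it does not reach arbitrary number fields.

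\section{From Hilbert modular forms to cohomology classes}

This section contains the automorphic part of the argument. We first pass from $\GL_n(\A_K)$ to $\SL_n(\cO_K)$, and then from $\GL_2$ to $\GL_n$.

\subsection{Restriction to $\SL_n$}
Write $K_\infty:=K\otimes\R$ and $\Gamma:=\SL_n(\cO_K)$. Let $\mathfrak{g}$ be the Lie algebra of $\SL_n(K_\infty)$, and let $C$ be its standard maximal compact subgroup. The space $\mathcal{S}(\Gamma)$ of cusp forms on $\Gamma\backslash\SL_n(K_\infty)$ is a direct sum of irreducible unitary $(\mathfrak{g},C)$-modules, and by definition
\[
H^\ast_{\mathrm{cusp}}(\Gamma,\C)=H^\ast(\mathfrak{g},C;\mathcal{S}(\Gamma)).
\]

\begin{definition}
A cuspidal representation $\Pi$ of $\GL_n(\A_K)$ is \emph{projectively unramified} if, at each finite place $v$, the component $\Pi_v$ is the twist of an unramified representation by a character of $K_v^\times$. Two cuspidal representations are \emph{projectively equivalent} if their Satake parameters are conjugate in $\PGL_n(\C)$ at almost all places.
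\end{definition}

A form on $\GL_n(\A_K)$ could a priori vanish on the component of the adelic quotient which corresponds to $\Gamma$. The next proof rules this out.

\begin{proposition}\label{prop:restriction}
Suppose that $\GL_n(\A_K)$ has $t$ projectively unramified cuspidal representations of weight zero, no two of which are projectively equivalent. Then $c_n(K)\geq t$.
\end{proposition}

\begin{proof}
Let $\Pi$ be one of these representations. At each finite place, let $\varphi_v\in\Pi_v$ be the twist of a spherical vector. It is fixed by $\SL_n(\cO_v)$, and $\GL_n(\cO_v)$ preserves the line that it spans. Put $V:=\Pi_\infty\otimes\bigotimes_v\varphi_v$. This space is stable under the standard maximal compact subgroup $U$ of $\GL_n(\A_K)$. Strong approximation gives
\[
\SL_n(K)\backslash\SL_n(\A_K)/\SL_n(\widehat{\cO}_K)=\Gamma\backslash\SL_n(K_\infty),
\]
so restriction of functions defines a $(\mathfrak{g},C)$-equivariant map $V\to\mathcal{S}(\Gamma)$.

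We claim that this map is not zero. Let $\delta$ be a finite id\`ele generating the different of $K$, and take Whittaker functions with respect to the standard additive character of $\A_K/K$. By \cite{CS}, the Whittaker function of $\varphi_v$ does not vanish at $\operatorname{diag}(\delta_v^{1-n},\dots,\delta_v^{-1},1)$. The global Whittaker function is an integral over unipotent matrices. Hence there are $\varphi\in V$ and $g\in\GL_n(\A_K)$ such that $\varphi(g)\neq 0$ and the finite part of $\det(g)$ is $\delta^{-n(n-1)/2}$.

By Hecke's theorem (see \cite[Chapter XIII]{Weil}), the ideal class of the different is a square. So the ideal class of $\det(g)$ is an $n$-th power, and
\[
\det(g)\in K^\times\cdot(\A_K^\times)^n\cdot\det(U).
\]
We can therefore write $g=\gamma szu$, with $\gamma\in\GL_n(K)$, $s\in\SL_n(\A_K)$, $z$ central and $u\in U$. The translate $u\varphi\in V$ does not vanish at $s$, which proves the claim.

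The image of $V$ thus contains an irreducible unitary $(\mathfrak{g},C)$-module with the infinitesimal character of the trivial representation. Every such module has non-zero $(\mathfrak{g},C)$-cohomology, by the theorems of Salamanca-Riba \cite{SR} and Vogan--Zuckerman \cite{VZ}.

Finally, let $v$ be a place at which $\Pi$ is unramified. The spherical Hecke algebra of $\SL_n(K_v)$ acts on the image of $V$ by the character attached to the image in $\PGL_n(\C)$ of the Satake parameter of $\Pi_v$. So the $t$ images lie in distinct Hecke eigenspaces, and their sum is direct.
\end{proof}

\subsection{Symmetric powers and base change}
Let $F$ be totally real. By a \emph{Hilbert form} we will always mean a cuspidal representation $\pi$ of $\GL_2(\A_F)$ whose component at each real place is the discrete series of weight two with trivial central character. It has \emph{CM} if $\pi\cong\pi\otimes\eta$ for some character $\eta\neq 1$.

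The theorem of Newton and Thorne \cite[Theorem A]{NT} says that, if $\pi$ does not have CM, then for every $m\geq 1$ there is a cuspidal representation $\Sym^m\pi$ of $\GL_{m+1}(\A_F)$ whose Langlands parameter at every place is the $m$-th symmetric power of that of $\pi$.

\begin{proposition}\label{prop:lifting}
Let $K/F$ be a finite solvable Galois extension, let $n\geq 2$, and let $\pi$ be a Hilbert form without CM.
\begin{itemize}
\item[(i)] There is a cuspidal representation $\Sym^{n-1}\pi_K$ of $\GL_n(\A_K)$, of weight zero, whose parameter at each place is the restriction of that of $\Sym^{n-1}\pi$.
\item[(ii)] Let $\pi'$ be another Hilbert form without CM. If $\Sym^{n-1}\pi_K$ and $\Sym^{n-1}\pi'_K$ are projectively equivalent, then $\pi'$ is a twist of $\pi$.
\end{itemize}
\end{proposition}

\begin{proof}
We use the following facts on base change along a cyclic extension $L'/L$ of prime degree (see \cite[Chapter 3, Theorems 3.1, 4.2 and 5.1]{AC} and \cite[Lemma VII.2.6]{HT}). Base change restricts the parameters at all places. It takes a cuspidal representation to a cuspidal one, unless the former is invariant under twisting by a non-trivial character of $\operatorname{Gal}(L'/L)$. Two cuspidal representations with the same base change differ by a character of $\operatorname{Gal}(L'/L)$.

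Write $K/F$ as a tower of such extensions. Suppose that, for a field $L$ of the tower, $\Sym^m\pi_L$ exists and is cuspidal for every $m\geq 1$. This holds for $L=F$. Let $\omega$ be the central character of $\pi_L$, and set
\[
A_j(\pi_L):=\Sym^{2j}\pi_L\otimes\omega^{-j}.
\]
This is a self-dual cuspidal representation of $\GL_{2j+1}(\A_L)$ with trivial central character, and $A_0(\pi_L)$ is trivial. For a Hecke character $\eta\neq 1$ of finite order, the Clebsch--Gordan formula gives an identity of partial $L$-functions
\[
L^S(s,\Sym^m\pi_L\times(\Sym^m\pi_L)^\vee\otimes\eta)=\prod_{j=0}^{m}L^S(s,A_j(\pi_L)\otimes\eta).
\]
The right hand side is holomorphic at $s=1$. By the criterion of Jacquet and Shalika for poles of Rankin--Selberg $L$-functions \cite{JS}, we obtain
\begin{equation}\label{eq:notwist}
\Sym^m\pi_L\otimes\eta\not\cong\Sym^m\pi_L.
\end{equation}
So all the symmetric powers stay cuspidal over the next field of the tower, and by induction over $K$. The archimedean parameters of $\Sym^{n-1}\pi_K$ restrict on $\C^\times$ to $\bigoplus_{k=0}^{n-1}(z/|z|)^{n-1-2k}$, so the weight is zero. This proves (i).

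Under the hypothesis of (ii), the isobaric sums of the $A_j(\pi_K)$ and of the $A_j(\pi'_K)$, for $0\leq j<n$, have the same Satake parameters at almost all places. They therefore have the same cuspidal constituents \cite[Theorem 4.4]{JS}, and comparing degrees gives $A_1(\pi_K)\cong A_1(\pi'_K)$.

We now descend the tower. If $A_1(\pi_{L'})\cong A_1(\pi'_{L'})$, then $A_1(\pi'_L)\cong A_1(\pi_L)\otimes\eta$ for a character $\eta$ of $\operatorname{Gal}(L'/L)$. Comparing central characters gives $\eta^3=1$. Self-duality and \eqref{eq:notwist} give $\eta^2=1$. Hence $\eta=1$, and in the end $A_1(\pi)\cong A_1(\pi')$. Two cuspidal representations of $\GL_2$ with the same adjoint lift are twists of each other, by Ramakrishnan's theorem \cite[Theorem 4.1.2]{Ra}.
\end{proof}

\section{Totally real fields}

In this section we prove Theorem \ref{thm:real}. Throughout, $F$ is a totally real field of degree $d$, with class number $h_F$ and narrow class number $h_F^+\leq 2^dh_F$.

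\begin{definition}
We attach three numbers to $F$:
\begin{itemize}
\item $t(F)$ is the number of Hilbert forms of level one without CM, counted up to twist;
\item $h^\ast(F)$ is the largest class number of a totally imaginary quadratic extension of $F$ unramified at all finite places, or $1$ if there is no such extension;
\item $z(F):=4^{-d}\,|\zeta_F(-1)|$.
\end{itemize}
\end{definition}

By the functional equation of $\zeta_F$, we have
\begin{equation}\label{eq:z}
z(F)=\frac{\Delta_F^{3/2}\,\zeta_F(2)}{(8\pi^2)^d}.
\end{equation}

\subsection{Counting Hilbert forms}
We count on a quaternion algebra, which allows us to avoid the elliptic terms of the trace formula.

\begin{proposition}\label{prop:count}
If $F\neq\Q$, then $t(F)\geq\frac{3}{16}z(F)-2h^\ast(F)$.
\end{proposition}

\begin{proof}
Let $N$ be the number of Hilbert forms of level one. We first show that
\begin{equation}\label{eq:all}
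N+h_F^+\geq\tfrac{3}{16}\,2^{-d}\,|\zeta_F(-1)|\,h_F=\tfrac{3}{16}\,2^dh_F\,z(F).
\end{equation}
The mass and area formulas used below can be found in \cite[Chapters 26 and 39]{Voi}.

Suppose that $d$ is even. Take a maximal order in the quaternion algebra over $F$ which is ramified exactly at the real places. By the Jacquet--Langlands correspondence its class number is $N+h_F^+$, the second term counting the characters which factor through the reduced norm. The class number is at least the mass, which equals $2^{1-d}|\zeta_F(-1)|h_F$ by Eichler's formula. This gives \eqref{eq:all}.

Suppose that $d$ is odd. Take a maximal order in a quaternion algebra which is ramified exactly at $d-1$ real places. The associated Shimura curve is compact, has $h_F^+$ connected components, and has total hyperbolic area $8\pi\cdot 2^{-d}|\zeta_F(-1)|h_F$. By the Jacquet--Langlands correspondence, the genera of its components add up to $N$. A congruence arithmetic Fuchsian group of genus $g$ has coarea at most $\frac{128\pi}{3}(g+1)$. Indeed, this follows from Zograf's inequality $\lambda_1\cdot\mathrm{area}\leq 8\pi(g+1)$ and the bound $\lambda_1\geq\frac{3}{16}$, as explained in \cite{LMR}. Summing over the components gives \eqref{eq:all}.

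Now let $\pi$ be a Hilbert form of level one with $\pi\cong\pi\otimes\eta$ and $\eta\neq1$. Then $\eta$ is quadratic and unramified at all finite places. By \cite{LL}, the form $\pi$ is induced from a Hecke character $\psi$ of the corresponding extension $E/F$. The archimedean parameters of $\pi$ are irreducible, so $E$ is totally imaginary. The ratio of two such characters $\eta$ is therefore a character of the class group of $F$, and there are at most $h_F$ possible fields $E$.

The character $\psi$ is unramified at the finite places, and equals $(z/|z|)^{\pm1}$ at each of the $d$ complex places. Once these signs are fixed, there are at most $h_E$ choices for $\psi$. So at most $2^dh_Fh^\ast(F)$ of our $N$ forms have CM. Since also $h_F^+\leq 2^dh_Fh^\ast(F)$, the number of those without CM is at least
\[
2^dh_F\left(\tfrac{3}{16}z(F)-2h^\ast(F)\right).
\]
Finally, if $\pi$ and $\pi\otimes\chi$ are both Hilbert forms of level one, then $\chi$ is a character of the narrow class group. Each twist class thus has at most $2^dh_F$ elements.
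\end{proof}

\subsection{Special values against class numbers}
Pazuki and Pengo \cite[Theorem 1.2]{PP} proved that $|\zeta_F^\ast(-1)|$ has the Northcott property with no restriction on the degree, by combining the functional equation with the discriminant bounds of Odlyzko and Poitou \cite{Po}. Similar comparisons underlie the finiteness theorems of Borel and Prasad \cite{BP}. Part (i) of the next proposition uses this argument, with room left for the factor $4^d$.

For part (ii), we also need the contribution of small primes to the discriminant bounds. We use it in the form given by Tsfasman and Vl\u{a}du\c{t}. Put $g_F:=\frac12\log\Delta_F$, and let $N_q(F)\leq d$ be the number of primes of $F$ of norm $q$. A sequence of pairwise non-isomorphic totally real fields is \emph{asymptotically exact} if the limits
\[
\phi_\infty:=\lim\frac{d}{g_F},\qquad \phi_q:=\lim\frac{N_q(F)}{g_F}
\]
exist for all prime powers $q$. The ratio $d/g_F$ is bounded for $F\neq\Q$, so every infinite set of totally real fields contains such a sequence. The unconditional basic inequality of \cite[\S 3]{TV} states that
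\begin{equation}\label{eq:basic}
\beta\,\phi_\infty+\sum_q b_q\,\phi_q\leq 1,
\end{equation}
where, writing $\gamma$ for Euler's constant,
\[
\beta:=\frac{1+\gamma+\log4\pi}{2}>2.054,\qquad b_q:=2\log q\sum_{m\geq1}\frac{1}{q^m+1}.
\]

\begin{proposition}\label{prop:values}
As $F$ runs through all totally real fields, the following hold:
\begin{itemize}
\item[(i)] $z(F)\geq\Delta_F^{0.43}$, with finitely many exceptions;
\item[(ii)] $h^\ast(F)/z(F)$ tends to zero.
\end{itemize}
\end{proposition}

\begin{proof}
It suffices to prove both statements along an asymptotically exact sequence. Note that $g_F\to\infty$ along it, by Hermite's theorem. From \eqref{eq:z} and \eqref{eq:basic} we get
\[
\liminf\frac{\log z(F)}{g_F}\geq 3-\phi_\infty\log(8\pi^2)\geq 3-\frac{4.369}{2.054}>0.87,
\]
which proves (i).

In view of (i), it remains to show that $h_E/z(F)\to0$ when each $F$ in the sequence comes with a totally imaginary quadratic extension $E$ unramified at all finite places. Here $|\Delta_E|=\Delta_F^2$, so the class number formula reads
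\[
h_E=\frac{w_E\,\Delta_F\,\kappa_E}{(2\pi)^d\,R_E},
\]
where $\kappa_E$ is the residue of $\zeta_E$ at $1$. The number of roots of unity satisfies $w_E\leq 8d^2$. The regulator satisfies $R_E\geq2^{d-2}R_F$ (see \cite[Proposition 4.16]{Wa}), and $R_F$ is bounded below by a positive absolute constant \cite{Zi}.

To bound the residue, consider
\[
\xi_E(s):=s(s-1)\,\Delta_F^s\,\bigl((2\pi)^{-s}\Gamma(s)\bigr)^d\,\zeta_E(s).
\]
This function is increasing for real $s\geq1$, because its logarithmic derivative is the sum of $\Re\frac{1}{s-\rho}$ over its zeros $\rho$. For $1<s\leq2$, the inequalities $\xi_E(1)\leq\xi_E(s)$, $\Gamma(s)\leq1$ and $\zeta_E(s)\leq\zeta_F(s)^2$ give
\[
\kappa_E\leq2\,\Delta_F^{s-1}\,\zeta_F(s)^2.
\]
Combining these bounds with \eqref{eq:z}, we find that
\begin{equation}\label{eq:ratio}
\frac{h_E}{z(F)}\ll d^2\,(2\pi)^d\,\Delta_F^{s-3/2}\,\frac{\zeta_F(s)^2}{\zeta_F(2)},
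\end{equation}
with an absolute implied constant.

Fix $s\in(1,2]$. Since $N_q(F)/g_F$ is uniformly bounded, dominated convergence gives
\[
\lim\frac{1}{g_F}\log\frac{\zeta_F(s)^2}{\zeta_F(2)}
=\sum_q\phi_q\log\frac{1-q^{-2}}{(1-q^{-s})^2}\leq\sum_qa_q\,\phi_q,
\]
where $a_q:=\log\frac{q+1}{q-1}$. Inserting this in \eqref{eq:ratio}, and then letting $s$ tend to $1$, we obtain
\begin{equation}\label{eq:limit}
\limsup\frac{1}{g_F}\log\frac{h_E}{z(F)}\leq-1+\phi_\infty\log2\pi+\sum_qa_q\,\phi_q.
\end{equation}
We have to show that the right hand side is negative. If $\phi_\infty=0$, then every $\phi_q$ vanishes and it equals $-1$. So assume that $\phi_\infty>0$, and compare $a_q$ with $b_q$:
\begin{itemize}
\item for $q\geq5$ we have $\log q\geq\frac{q+1}{q-1}$, so $a_q\leq\frac{2}{q-1}\leq\frac{2\log q}{q+1}\leq b_q$;
\item $a_4<0.52<\frac25\log4<b_4$;
\item $a_3<0.70<2\left(\frac14+\frac1{10}\right)\log3<b_3$;
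\item $a_2<1.10$, while $b_2>2\left(\frac13+\frac15+\frac19+\frac1{17}\right)\log2>0.97$.
\end{itemize}
As $\phi_2\leq\phi_\infty$, the inequality \eqref{eq:basic} yields
\[
\sum_qa_q\,\phi_q\leq0.13\,\phi_\infty+\sum_qb_q\,\phi_q\leq1-1.924\,\phi_\infty.
\]
Since $\log2\pi<1.838$, the right hand side of \eqref{eq:limit} is at most $-0.086\,\phi_\infty$, which is negative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
By Propositions \ref{prop:count} and \ref{prop:values}, all but finitely many totally real fields satisfy
\[
t(F)\geq\tfrac18z(F)\geq\Delta_F^{2/5}.
\]
Choose one form $\pi$ in each of the $t(F)$ twist classes. By Proposition \ref{prop:lifting}, the representations $\Sym^{n-1}\pi_K$ are cuspidal, of level one and weight zero. No two of them are projectively equivalent, and in particular no two are twists of each other. Proposition \ref{prop:restriction} then gives $c_n(K)\geq t(F)$.
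\end{proof}

\begin{remark}
In odd degree the argument is explicit. A quadratic Hecke character which is unramified at the finite places and non-trivial at every real place takes the value $(-1)^d$ at the principal id\`ele $-1$. So for odd $d$ no Hilbert form of level one has CM, and \eqref{eq:all} gives $t(F)\geq\frac3{16}z(F)-1$. By \eqref{eq:z}, every totally real field of odd degree and root discriminant at least $27$ satisfies $c_n(F)>0$ for all $n\geq2$.
\end{remark}

\section{Abelian extensions of totally real fields}\label{sec:abelian}

Theorem \ref{thm:real} leaves us with the extensions of finitely many totally real fields. We treat these base fields one at a time, so the implied constants in this section may depend on $F$.

\subsection{Forms with inertia of order four}
Let $\fp$ be a prime of $F$ of odd norm $q$, and let $\theta$ be a character of order four of the inertia group $I_\fp$. It is tame, and $\theta^2$ is the only character of order two of $I_\fp$.

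\begin{definition}
We denote by $\cH(F,\fp)$ the set of Hilbert forms which are unramified at every finite place other than $\fp$, and whose parameter at $\fp$ restricts to $\theta\oplus\theta^{-1}$ on $I_\fp$.
\end{definition}

Since $\theta\neq\theta^{-1}$, the monodromy operator of such a parameter is zero. The component at $\fp$ is a principal series if $q\equiv1\pmod4$, and is supercuspidal if $q\equiv3\pmod4$. Its type is an irreducible representation of $\PGL_2(\mathbb{F}_q)$, of dimension $q+1$ in the first case and $q-1$ in the second.

\begin{proposition}\label{prop:ramified}
Fix $F$. The number of twist classes of forms without CM in $\cH(F,\fp)$ tends to infinity with $q$.
\end{proposition}

\begin{proof}
The local conditions defining $\cH(F,\fp)$ are compatible with the trivial central character. Weinstein's count of Hilbert modular forms with prescribed inertial type \cite[Theorem 1.1]{We} therefore applies. In our case it states that
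\begin{equation}\label{eq:weinstein}
|\cH(F,\fp)|=2^{1-d}\,|\zeta_F(-1)|\,h_F\,q+O(1).
\end{equation}

Suppose that $\pi$ and $\pi\otimes\chi$ both belong to $\cH(F,\fp)$. Then $\chi$ has finite order and is unramified at the finite places other than $\fp$. Comparing central characters shows that $\chi^2$ is unramified at $\fp$. There are at most $2h_F^+$ such characters, so the twist classes in $\cH(F,\fp)$ have bounded size.

For the same reason, the forms with CM in $\cH(F,\fp)$ are induced from at most $2h_F^+$ quadratic extensions $E/F$. Each of these is totally imaginary and has relative discriminant dividing $\fp$, so $|\Delta_E|\leq\Delta_F^2\,q$. The inducing character is unramified away from $\fp$. There are at most two choices for it at each complex place, and at most two for its restriction to the units at each place above $\fp$. Hence each $E$ contributes at most $2^{d+2}h_E$ forms.

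In fixed degree, Minkowski's bound gives $h_E\ll_\varepsilon|\Delta_E|^{1/2+\varepsilon}$. So only $O(q^{3/4})$ elements of $\cH(F,\fp)$ have CM, and the proposition follows from \eqref{eq:weinstein}.
\end{proof}

\subsection{The Northcott property}
We can now put the two constructions together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $B\geq0$. Call $K\in\mathcal{A}$ \emph{good} if, for every $n\geq2$, the group $\GL_n(\A_K)$ has more than $B$ cuspidal representations of weight zero which are projectively unramified, pairwise not projectively equivalent, and of level one when $n$ is odd. By Proposition \ref{prop:restriction}, it is enough to show that all but finitely many $K\in\mathcal{A}$ are good.

Let $K$ be abelian over the totally real field $F_0$. Let $F\subseteq K$ be the field fixed by the complex conjugations attached to the real places of $F_0$. Then $F$ is totally real, and $\operatorname{Gal}(K/F)$ is an elementary abelian $2$-group of order at most $2^{[F:\Q]}$. By Propositions \ref{prop:count} and \ref{prop:values}, we have $t(F)>B$ unless $F$ lies in a finite set depending only on $B$. When $t(F)>B$, the field $K$ is good by Proposition \ref{prop:lifting}.

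We may thus fix $F$. By Proposition \ref{prop:ramified}, there is a finite set $\Sigma$ of primes of $F$, containing those above $2$, such that $\cH(F,\fp)$ contains more than $B$ twist classes without CM whenever $\fp\notin\Sigma$. Only finitely many extensions of $F$ of degree at most $2^{[F:\Q]}$ are unramified at all the primes outside $\Sigma$. So we may also assume that $K/F$ ramifies at some $\fp\notin\Sigma$.

Choose more than $B$ forms $\pi\in\cH(F,\fp)$ without CM, no two of which are twists of each other. By Proposition \ref{prop:lifting}, the representations $\Sym^{n-1}\pi_K$ are cuspidal of weight zero, and pairwise not projectively equivalent. They are unramified away from $\fp$.

Let $w$ be a place of $K$ above $\fp$. The extension $K_w/F_\fp$ is tamely ramified, so its ramification index is two and its absolute inertia group is $I_w=\ker(\theta^2)$. The characters $\theta$ and $\theta^{-1}$ agree on $I_w$, where they take the values $\pm1$. Hence $I_w$ acts on the parameter of $\Sym^{n-1}\pi_K$ through the scalar $\theta^{n-1}$, and the monodromy operator is zero. This parameter is therefore a sum of characters which agree on $I_w$, and so it is the twist of an unramified parameter. If $n$ is odd, then $\theta^{n-1}$ is trivial on $I_w$, and the parameter is itself unramified. Thus $K$ is good.
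\end{proof}

\begin{remark}
For even $n$, the local characters which remove the ramification above $\fp$ need not come from a global character of finite order unramified elsewhere. They do not when $F=\Q$, $\fp=(p)$ and $K=\Q(\sqrt{-p})$ with $p\equiv3\pmod4$, because the quadratic character of $\mathbb{F}_p^\times$ is non-trivial on the global unit $-1$. This is why Theorem \ref{thm:main} covers every $n$ for $\SL_n$, but only odd $n$ for $\GL_n$.
\end{remark}

\end{document}
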